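\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\diam}{\mathrm{diam}\,}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Level correlations of band matrices]{Non-crossing half-pairings and the level correlations of two-dimensional band matrices}
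\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kravtsov--Lerner law for the eigenvalue correlations of two-dimensional Gaussian block band matrices. For small mesoscopic separations $\omega$ the correlation is proportional to $1/\omega$. It is negative for real matrices and positive for quaternion matrices, and its coefficient vanishes for complex matrices. We compute the coefficient using non-crossing half-pairings. We also extend the Altshuler--Shklovskii formula down to the Thouless energy.
\end{abstract}

\maketitle

\section{Introduction}

In 1986 Altshuler and Shklovskii \cite{as} predicted how the eigenvalues of a disordered metal are correlated when their separation $\omega$ exceeds the Thouless energy. In dimension $d$ the correlation should behave like $\omega^{d/2-2}$, but for $d=2$ the coefficient of this power vanishes. Kravtsov and Lerner \cite{kl} argued in 1995 that the correlation in two dimensions is then produced entirely by weak localization. According to them it is a small multiple of $1/\omega$, has opposite signs in the orthogonal and symplectic classes, and is much smaller in the unitary class.

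Erd\H{o}s and Knowles \cite{ek1,ek2} proved the Altshuler--Shklovskii formulas for band matrices of width $W$, on scales $\omega\gg W^{-d/3}$. For $d=2$ they found a correlation of order $\log(1/\omega)$, and pointed out that this differs from the prediction of Kravtsov and Lerner. To our knowledge it has remained open whether the prediction holds on smaller scales.

We shall show that it does, for Wegner's orbital model \cite{w}. This is a Gaussian band matrix $H$ with blocks of size $N=W^2$, indexed by a two-dimensional torus of side $L$. Let $\sigma=1,0,-1$ according as $H$ is real, complex or quaternion. Let $\cN_i=\Tr f_i((H-E)/\omega)$, where $|E|<2$ and $f_1,f_2$ are smooth with disjoint compact supports. Theorem \ref{thm:main} says that for $L\le N^{1/\epsilon}$ and $N^\epsilon L^{-2}\le\omega\le N^{-\epsilon}$
\begin{multline}\label{eq:kl}
\frac{\Cov(\cN_1,\cN_2)}{L^2}
=-\frac{\sigma\,\omega}{4\pi^3v^2(4-E^2)^{3/2}N}\iint\frac{f_1(x)f_2(y)}{|x-y|}\,dx\,dy\\
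+O\big(\omega^2\log N+\omega N^{-2+\epsilon}\big).
\end{multline}
Here $v$ is the variance of the band profile, and $L^{-2}$ is the order of the Thouless energy. The first error term has the size of the term of Erd\H{o}s and Knowles. The Kravtsov--Lerner term dominates it when $\omega\ll1/(N\log N)$, so the two answers belong to different ranges of $\omega$.

Our starting point is Mingo's description \cite{m} of the $1/N$ term in the moments of the Gaussian orthogonal ensemble. He showed that it counts non-crossing half-pairings: non-crossing partitions with one marked block, whose points are paired antipodally, and otherwise only pairs. The unmarked pairs can be summed by the semi-circle law, which leaves a single bundle of twisted strings. We carry this out for two traces and a band profile. Only four configurations of bundles survive, and their sum gives the main term of (\ref{eq:kl}).

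We must also show that the $1/N$ expansion stays valid when $\omega$ is far smaller than $1/N$. For this we use the flow method of \cite{sw,dy,yy}. The loop equations, and the use of Ward identities to stabilize them, are due to Yau and Yin \cite{yy}; for real matrices in one dimension see \cite{er}. Local laws for complex matrices in two dimensions were proved by Dubova, Yang, Yau and Yin \cite{dyyy}, whose square root cancellation we use, and by Lai and Yang \cite{ly}, who introduced the use of operator and Hilbert--Schmidt norms of blocks to close the equations at loops of length two. Such local laws bound the fluctuations of the resolvent. We need the first two terms of their covariance, in all three classes, and we prove every estimate that we use.

In \S\ref{sec:model} we define the model, and in \S\ref{sec:pairings} we count the diagrams. In \S\ref{sec:sing} we find the singularity of their sum at coinciding energies. In \S\ref{sec:loops} we derive the loop equations, in \S\ref{sec:linear} we study their linear part, and in \S\ref{sec:est} we estimate their solutions. In \S\ref{sec:main} we prove (\ref{eq:kl}).

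\section{The orbital model}\label{sec:model}

\begin{notation}
Fix a finitely supported probability $S$ on $\bZ^2$ which is invariant under rotation by $\pi/2$. We assume that $S(0)>0$ and that the support of $S$ generates $\bZ^2$. Let $v$ be the variance of either coordinate. We also regard $S$ as a convolution operator, on $\bZ^2$ or on $\bT=(\bZ/L\bZ)^2$, with entries $S_{ab}=S(a-b)$.

Our matrices act on $\bigoplus_{a\in\bT}\mathbb C^N$. Let $P_a$ be the projection onto the summand at the site $a$, let $A_{ab}=P_aAP_b$, and let $\tr=N^{-1}\Tr$. Let $Y$ be a centred complex Hermitian Gaussian matrix with $\E(Y_{ij}Y_{kl})=\delta_{il}\delta_{jk}S_{ab}/N$, where $a$ and $b$ are the sites of the indices $i$ and $j$.

For $\sigma=0$ we put $H=Y$. For $\sigma=\pm1$ we put $H=(Y+Y^t)/\sqrt2$. Here $A^t$ is the transpose $A^{\mathsf T}$ if $\sigma=1$. If $\sigma=-1$ then $N$ is even and $A^t=JA^{\mathsf T}J^{-1}$, where $J$ is the standard symplectic matrix at each site. In the last case the eigenvalues are double, and traces count them twice.
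\end{notation}

Covariances are always bilinear. From the definition we have
\begin{equation}\label{eq:wick}
\begin{split}
\E(HAH)&=\sum_{a,b}S_{ab}\Big(\tr(AP_b)P_a+\frac\sigma NP_aA^tP_b\Big),\\
\E\big(\Tr(AH)\Tr(BH)\big)&=\sum_{a,b}S_{ab}\,\tr\big(P_aAP_b(B+\sigma^2B^t)\big).
\end{split}
\end{equation}

For non-real $z$ let $m(z)$ be the root of $m^2+zm+1=0$ with $|m|<1$. Given $z_1,z_2$ we write $m_i=m(z_i)$, $\partial_i=\partial/\partial z_i$ and
\[
\Theta=\frac{m_1m_2S}{1-m_1m_2S},\qquad\Psi_i=\frac{m_i^2S}{1-m_i^2S}.
\]
Identifying a convolution operator with its kernel, we set
\begin{align*}
F_0&=2\sum_{l\ge1}\frac{(m_1m_2)^l}{l}S^l(0),\\
F_1&=\Theta(0)^2+\sum_{i=1}^2\Big(\sum_x\Theta(x)^2\Psi_i(x)+\frac{2\Theta(0)\Psi_i(0)}{1-m_i^2}\Big).
\end{align*}
These definitions make sense both on $\bT$ and on $\bZ^2$.

\section{The covariance and non-crossing half-pairings}\label{sec:pairings}

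\begin{theorem}\label{thm:diagrams}
For $\sigma=1$ we have on $\bT$, as formal series in $z_1^{-1}$ and $z_2^{-1}$,
\[
\frac1{L^2}\sum_{k_1,k_2\ge1}\frac{\Cov(\Tr H^{k_1},\Tr H^{k_2})}{k_1k_2\,z_1^{k_1}z_2^{k_2}}=F_0+\frac{F_1}N+O(N^{-2}).
\]
For $\sigma=0$ the same series is $F_0/2+O(N^{-2})$.
\end{theorem}

\begin{proof}
Let $\sigma=1$. Wick's formula writes the covariance as a sum over pairings of $k_1+k_2$ points on two circles which connect the circles, each pair being either straight or twisted. Gluing the sides of two polygons accordingly gives a map with two faces on a surface of Euler characteristic $\chi$ (see \cite{gj}). Its weight is $N^{\chi-2}$ times the sum, over all assignments of sites to the vertices, of the product of $S_{ab}$ over the edges. So the sphere gives the leading term, and the projective plane gives the next one.

A vertex of degree one is a straight pair of neighbouring points. Deleting it does not change the weight, because $\sum_bS_{ab}=1$. We delete such pairs until none is left, and $l_i\ge1$ points remain on the $i^{th}$ circle. The deleted pairs form a non-crossing half-pairing with $l_i$ through strings, where now $l_i$ may be odd. The two half-pairings and the reduced gluing can be chosen independently, and they determine the original gluing.

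There are $\binom k{(k-l)/2}$ half-pairings of $k$ points with $l$ through strings \cite[Lemma 13]{amsw}. By Lagrange inversion
\[
\sum_k\frac1k\binom k{(k-l)/2}z^{-k}=\frac{(-m(z))^l}{l}.
\]
As $l_1+l_2$ is even, we must sum the weights of the reduced gluings against $m_1^{l_1}m_2^{l_2}/(l_1l_2)$. A map with labelled faces comes from $4l_1l_2/|\mathrm{Aut}|$ gluings. Hence each such map with no vertex of degree one is counted with the factor $4/|\mathrm{Aut}|$.

On the sphere these maps are the cycles of length $l$, with $|\mathrm{Aut}|=2l$. They give $F_0$.

On the projective plane we also suppress the vertices of degree two, as in \cite{fs}. Summing over the subdivisions of an edge gives $\Theta$ if the edge separates the two faces, and $\Psi_i$ if it has the $i^{th}$ face on both sides. The remaining map has one more edge than it has vertices. So it has one vertex of degree four or two vertices of degree three. The table lists all the possibilities, with $i$ denoting the larger face.
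\begin{center}\small
\begin{tabular}{l|c|c|l}
map&faces&$|\mathrm{Aut}|$&contribution\\\hline
two crossing twisted loops at a vertex&$2,2$&4&$\Theta(0)^2$\\
a straight and a twisted loop at a vertex&$1,3$&2&$2\Theta(0)\Psi_i(0)$\\
the same two loops joined by an edge&$1,5$&2&$2\Theta(0)\Psi_i(0)\sum_x\Psi_i(x)$\\
two vertices joined by three edges&$2,4$&4&$\sum_x\Theta(x)^2\Psi_i(x)$
\end{tabular}
\end{center}
Since $1+\sum_x\Psi_i(x)=1/(1-m_i^2)$, the total is $F_1$.

For $\sigma=0$ all pairs are straight. Then $\chi$ is even, and only half of the gluings of the sphere occur.
\end{proof}

\begin{example}
In the last three rows, the twisted edge inside the larger face is the antipodally paired block of \cite{m}. As a check, take a single site. By scaling, $\Cov(\Tr H^2,\Tr H^k)=2k\,\E(\tr H^k)$. So the coefficient of $z_1^{-2}$ in $F_1$ should generate the infinitesimal moments found in \cite{m}. This coefficient is indeed
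\[
m_2^2+3m_2^4+5m_2^6+7m_2^8+\cdots=z_2^{-2}+5z_2^{-4}+22z_2^{-6}+93z_2^{-8}+\cdots.
\]
\end{example}

\section{The singularity at coinciding energies}\label{sec:sing}

In this section we work on $\bZ^2$. The Fourier transform $\hat S$ takes its values in $[2S(0)-1,1]$. It equals $1$ only at $p=0$, where $\hat S(p)=1-v|p|^2/2+O(|p|^4)$. If $\zeta$ is near a point of the closed unit disc other than $1$, then $1-\zeta\hat S$ has no zero in a complex strip, and the kernel of $(1-\zeta S)^{-1}$ decays exponentially.

Fix $|E|<2$ and let $z_1,z_2$ be near $E$. If they lie in the same half plane, it follows that $\partial_1\partial_2F_0$ and $\partial_1\partial_2F_1$ are bounded. If $\im z_1>0>\im z_2$ we use the coordinates
\[
m_1=e^{-u/2+i\phi},\qquad m_2=e^{-u/2-i\phi}.
\]
Since $m'=m^2/(1-m^2)$, we have
\[
\partial_1\partial_2=q\,\big(\partial_u^2+\tfrac14\partial_\phi^2\big),\qquad q=\frac{m_1m_2}{(1-m_1^2)(1-m_2^2)}.
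\]
For real $z_1,z_2$ the numbers $q$ and $\phi$ are real and $u$ is purely imaginary. Put $\rho=\frac12\sqrt{4-E^2}$. Up to factors $1+O(|z_1-E|+|z_2-E|)$ we have
\begin{equation}\label{eq:coords}
\sin\phi=\rho,\qquad q=\frac1{4\rho^2},\qquad u=\frac{z_1-z_2}{2i\rho}.
\end{equation}

\begin{lemma}\label{lem:sing}
There is an analytic function $\beta(\phi)$, real for real $\phi$, such that
\begin{align*}
\partial_1\partial_2F_0&=\frac q{\pi vu}+O(|\log u|),\\
\partial_1\partial_2F_1&=\frac qu\Big(-\frac{\log u}{4\pi^2v^2\sin^2\phi}+\beta(\phi)\Big)+O(|\log u|^2).
\end{align*}
\end{lemma}

\begin{proof}
In the Fourier integral for $\Theta(x)$, the region $\hat S\le e^{-\tau_0}$ contributes a function analytic for $|u|\le\tau_0/2$. On the rest we put $\hat S=e^{-\tau}$ and integrate over level curves. This gives $\int_0^{\tau_0}\nu(\tau,x)(e^{u+\tau}-1)^{-1}d\tau$. For small $\tau_0$ the analytic Morse lemma shows that $\nu$ is analytic for $|\tau|\le2\tau_0$, and bounded there by $Ce^{C\sqrt{\tau_0}|x|}$. Averaging $\cos(p\cdot x)$ over a level curve we get
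\[
\nu(0,0)=\frac1{2\pi v},\qquad\nu(\tau,x)=\nu(\tau,0)\Big(1-\frac{\tau|x|^2}{2v}+O_x(\tau^2)\Big).
\]
Hence $\Theta(x)=-\nu(-u,x)\log u+b(u,x)$, with $b$ analytic in $u$ and obeying the same bound. We take $\tau_0$ so small that the decay of $\Psi_i$ beats this growth. Then
\[
F_1=A_2\log^2u+A_1\log u+A_0,
\]
where the $A_j$ are analytic in $(u,\phi)$ and real for real arguments.

To find $A_2$ we use
\[
1+\sum_{i,x}\Psi_i(x)=\frac{1-e^{-2u}}{(1-m_1^2)(1-m_2^2)}=\frac u{2\sin^2\phi}+O(u^2),
\]
\[
\sum_{i,x}|x|^2\Psi_i(x)=\sum_i\frac{2vm_i^2}{(1-m_i^2)^2}=-\frac v{\sin^2\phi}+O(u).
\]
These give
\[
A_2=\nu(-u,0)^2+\sum_{i,x}\nu(-u,x)^2\Psi_i(x)=-\frac u{8\pi^2v^2\sin^2\phi}+O(u^2).
\]
Since $\nu(0,x)$ does not depend on $x$, the number $-\pi vA_1(0,\phi)$ is the limit as $u\to0$ of
\[
\Theta(0)+\sum_i\Big(\sum_x\Theta(x)\Psi_i(x)+\frac{\Psi_i(0)}{1-m_i^2}\Big).
\]
By partial fractions $\sum_x\Theta(x)\Psi_1(x)=(m_1\Theta(0)-m_2\Psi_1(0))/(m_2-m_1)$, and symmetrically for $\Psi_2$. So the terms with $\Theta(0)$ cancel. The coefficient of $\Psi_1(0)$ is $1/(1-m_1^2)-m_2/(m_2-m_1)$, which vanishes when $m_1m_2=1$, and likewise for $\Psi_2(0)$. Thus $A_1(0,\phi)=0$. Differentiating now gives the second formula. The first follows from $\partial_uF_0=-2\Theta(0)$.
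\end{proof}

Cancellations like those of $A_2$ and $A_1$ at $u=0$ are known in physics from the work of Hikami \cite{h}.

\section{Loops and their equations}\label{sec:loops}

\begin{notation}\label{not:flow}
Fix $\kappa,\gamma>0$. In \S\S\ref{sec:loops}--\ref{sec:est} we assume that
\[
|\re z_i|\le2-\kappa,\qquad\eta\le|\im z_i|\le1,\qquad\eta^{-1/2}\le L\le N^\gamma,
\]
and all estimates are uniform under these conditions. A \textit{parameter} is one of $z_1,z_2,\bar z_1,\bar z_2$. For a parameter $z$ the number $m=m(z)$ lies in the same half plane as $z$, with $|\im m|\ge c$ and $|m|\le1-c\eta$.

Let $H_t$, $0\le t\le1$, be a matrix Brownian motion with $H_0=0$ and $H_1=H$. To a parameter $z$ we attach
\[
z(t)=z+(1-t)m,\qquad G=(H_t-z(t))^{-1}.
\]
Then $G=m$ at $t=0$, and $G=(H-z)^{-1}$ at $t=1$. Put $\ell_t=(\eta+1-t)^{-1/2}$, so that $|\im z(t)|\ge c\ell_t^{-2}$ and $\int_0^1\ell_t^2\,dt\le C\log N$.

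Given such resolvents $G_1,\dots,G_k$ with $k\ge2$, the \textit{loop} of length $k$ is
\[
T(x_1,\dots,x_k)=\tr(G_1P_{x_1}\cdots G_kP_{x_k}).
\]
The loop of length one is $T(x)=\tr(GP_x)-m$. Indices are read cyclically, and $\zeta_i$ is the product of the values of $m$ for $G_i$ and $G_{i+1}$. A loop is \textit{alternating} if consecutive parameters always lie in opposite half planes. It is \textit{pure} if all its parameters are equal.
\end{notation}

For parameters in opposite half planes we have the Ward identity
\begin{equation}\label{eq:ward}
\sum_xGP_xG'=\frac{G-G'}{z(t)-z'(t)},\qquad|z(t)-z'(t)|\ge c\ell_t^{-2}.
\end{equation}
It expresses the sum of an alternating loop over one site through shorter loops.

For $i\le j$ write the product in a loop as $AWA'$, where $W=G_iP_{x_i}\cdots G_j$. By It\^o's formula and (\ref{eq:wick}),
\begin{equation}\label{eq:ito}
dT=\cQ(T,T)\,dt+\frac\sigma N\,\cC(T)\,dt+dM,
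\end{equation}
where
\begin{align*}
\cQ(T,T)&=\sum_{i\le j}\sum_{a,b}S_{ab}\,\tr(AG_iP_aG_jA')\,\big(\tr(WP_b)-\delta_{ij}m\big),\\
\cC(T)&=\sum_{i\le j}\sum_{a,b}S_{ab}\,\tr(AG_iP_aW^tP_bG_jA'),\\
dM&=-\sum_i\tr(Z_i\,dH_t),\qquad Z_i=G_iP_{x_i}G_{i+1}\cdots P_{x_{i-1}}G_i.
\end{align*}
In $\cQ$ the value of $m$ is that of $G_i$. The terms of $\cQ$ are products of two loops of total length $k+2$. For $\sigma\ne0$ we have $G^t=G$, so the terms of $\cC$ are loops of length $k+2$. For two loops, (\ref{eq:wick}) gives $N^2dM\,dM'=\cV(T)\,dt$, where $\cV(T)$ is a sum of loops of length $k+k'+2$ with two sites summed against $S_{ab}$. In particular
\begin{equation}\label{eq:qv}
|dM|^2\le CN^{-3}\sum_i\sum_{a,b}S_{ab}\|(Z_i)_{ab}\|_{\mathrm{HS}}^2\,dt.
\end{equation}

Let $K$ solve $\dot K=\cQ(K,K)$ with the same initial values as $T$. For length one $K=0$, and for length two $K$ is $K_\zeta=\zeta(1-t\zeta S)^{-1}$. In the linearization of $\cQ$ at $K$, the terms which keep the length of the unknown form the operator
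\[
\cL=\sum_{i=1}^k\big(SK_{\zeta_i}\text{ acting on the variable }x_i\big).
\]
All other terms involve shorter unknowns. For length at least three the equation for $K$ is linear, given the shorter loops. So $K$ exists and is analytic on $[0,1]$.

Put $X=N(T-K)$. A \textit{moment} is a function $\mu=\E(X_1\cdots X_p)$ of $t$ and of the sites of $p\ge0$ loops. By (\ref{eq:ito}) the moments satisfy
\begin{equation}\label{eq:moments}
\dot\mu=\cL\mu+\cA\mu+N^{-1}\cB\mu,
\end{equation}
with operators which do not depend on $N$. Here $\cL$ acts on each factor in turn. The operator $\cA$ replaces one factor by the shorter linear terms or by $\sigma\cC(K)$, or two factors by $\cV(K)$. So it lowers the total length. The operator $\cB$ replaces one factor by $\cQ(X,X)+\sigma\cC(X)$, or two factors by $\cV(X)$.

We define $\mu^{(j)}$, by induction on $j$ and on the total length, through
\[
\dot\mu^{(j)}=\cL\mu^{(j)}+\cA\mu^{(j)}+\cB\mu^{(j-1)},\qquad\mu^{(-1)}=0.
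\]
For $p\ge1$ the initial values are zero, and for $p=0$ we take $\mu^{(j)}=\delta_{j0}$. These functions are analytic on $[0,1]$ and independent of $N$.

Let $X_{z}$ denote $X$ for the loop of length one with parameter $z$. Substitute $\sum_jN^{-j}\mu^{(j)}$ for each moment in $\Cov(X_{z_1}(0),X_{z_2}(y))$, and call the coefficient of $N^{-j}$ in the result $c_j(y)$.

\begin{lemma}\label{lem:formal}
The function $K$, and the function $\mu^{(0)}$ for $p=1$, satisfy the same Ward identities as $T$ and $X$ respectively. For length two they are symmetric in the two sites. At $t=1$ we have on $\bT$
\[
\sum_yc_0(y)=\frac{1+\sigma^2}2\,\partial_1\partial_2F_0,\qquad\sum_yc_1(y)=\sigma\,\partial_1\partial_2F_1.
\]
\end{lemma}

\begin{proof}
Differentiate (\ref{eq:moments}) repeatedly at $t=0$. This shows that each Taylor coefficient of $\mu$ is a polynomial in $1/N$, whose coefficient of $N^{-j}$ is the corresponding Taylor coefficient of $\mu^{(j)}$. Now $\E T=K+N^{-1}\E X$ satisfies the Ward identities for every $N$. For length two it is symmetric, being invariant under translations and under $x\mapsto-x$. Comparing coefficients and using analyticity gives the first two claims.

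The Taylor series in $t$ of the covariance of two traces of resolvents is given by Wick's formula. Moreover $H_t$ has the law of $\sqrt tH$, and $m(z(t)/\sqrt t)=\sqrt t\,m(z)$. So for $\sigma=0,1$ Theorem \ref{thm:diagrams} identifies the Taylor series of $\sum_yc_j(y)$ with that of the stated multiple of $t^{-1}(\partial_1\partial_2F_j)(z_1(t)/\sqrt t,z_2(t)/\sqrt t)$. Both functions are analytic on $[0,1]$, so they agree at $t=1$.

Finally, for $\sigma=\pm1$ the equations for the moments of $\sigma X$ contain $\sigma$ and $N$ only through $\sigma/N$. This gives the case $\sigma=-1$, an instance of the duality of \cite{mw}.
\end{proof}

\section{The linear equation}\label{sec:linear}

\begin{notation}
We write $a\prec b$ if, for all $\epsilon,D>0$ and large $N$, with probability at least $1-N^{-D}$ we have $|a|\le N^\epsilon b$ for all sites and times under consideration. For a function $A$ of $k$ sites and a fixed $B>2k$ put
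\[
w_t(r)=(1+r/\ell_t)^{-B},\qquad\|A\|_t=\max_x|A(x)|/w_t(\diam x).
\]
For such functions, $A\prec\alpha$ means that $\|A\|_t\prec\alpha$ for every $B$. We call $A$ \textit{balanced} if its sum over $x_1$ vanishes, its sum over $x_2$ vanishes, and, when $k=2$, it is symmetric. The operator $\cL$ preserves the balanced functions.
\end{notation}

The propagator of $\cL$ from time $s$ to time $t$ is
\[
U_{s,t}=\bigotimes_i\frac{1-s\zeta_iS}{1-t\zeta_iS}=\bigotimes_i\big(1+(t-s)g_i\big),
\]
where $g_i=SK_{\zeta_i}$ at time $t$. If the two parameters in $\zeta_i$ lie in the same half plane then $|g_i(x)|\le Ce^{-c|x|}$, as at the start of \S\ref{sec:sing}. In all cases
\begin{equation}\label{eq:kernel}
|g_i(x)|\prec e^{-c|x|/\ell_t},\qquad\sum_x|g_i(x+h)-g_i(x)|^2\prec|h|^2.
\end{equation}
Indeed $|\hat S(p+i\theta)|\le1-c|p|^2+C|\theta|^2$ for small $\theta$. So $|1-t\zeta_i\hat S(p+i\theta)|\ge c(\ell_t^{-2}+|p|^2)$ for $|\theta|\le c/\ell_t$. Shifting the contour gives the first bound on $\bZ^2$, and we may periodize because $L\ge\ell_t$. Plancherel's theorem on $\bT$ gives the second.

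\begin{lemma}\label{lem:prop}
We have $\|U_{s,t}A\|_t\prec(\ell_t/\ell_s)^2\|A\|_s$. If the loop is not alternating, or if $A$ is balanced, then $\|U_{s,t}A\|_t\prec\|A\|_s$.
\end{lemma}

\begin{proof}
Let $\|A\|_s=1$, and write $U_{s,t}A(x)$ as a sum over the arguments $a$ of $A$. Since $t-s\le\ell_s^{-2}$, the kernel of $U_{s,t}$ has total mass $\prec(\ell_t/\ell_s)^{2k}$.

Suppose first that $\diam x\ge\ell_t\log^2N$. The terms with some $|x_i-a_i|\ge\frac14\diam x$ are negligible by (\ref{eq:kernel}). In the others $\diam a\ge\frac12\diam x$, so $|A(a)|\le C(\ell_s/\ell_t)^Bw_t(\diam x)$. As $B>2k$, we get $U_{s,t}A(x)\prec w_t(\diam x)$.

For the remaining $x$ we may ignore the weight $w_t(\diam x)$. Expand the tensor product. Call a factor $(t-s)g_i$ \textit{long} if its parameters lie in opposite half planes. The other factors have bounded mass. If a term has a factor which is not long, we sum the variables of the long factors against $w_s(\diam a)$. Each costs $C\ell_s^2$, which is cancelled by $t-s$.

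If all factors are long, the loop is alternating. Summing over the relative positions of the $a_i$ costs $C\ell_s^{2k-2}$, and summing over translations costs $\prec\ell_t^2$. This gives the first claim.

Now let $A$ be balanced. For $k\ge4$ we may replace $g_i(x_i-a_i)$ by $g_i(x_i-a_i)-g_i(x_i-a_3)$ for $i=1,2$. For $k=2$ we use
\[
\sum_{a,b}A(a,b)f(a)f'(b)=-\frac12\sum_{a,b}A(a,b)(f(a)-f(b))(f'(a)-f'(b)).
\]
In either case there are two differences. By Cauchy--Schwarz and (\ref{eq:kernel}), the sum over translations is now $\prec(\diam a)^2$. The sum of $(\diam a)^2w_s(\diam a)$ over relative positions is at most $C\ell_s^{2k}$, which is cancelled by $(t-s)^k$.
\end{proof}

We apply this to equations
\begin{equation}\label{eq:sde}
d\Delta=(\cL\Delta+\Xi)\,dt+\sum_\nu\Gamma_\nu\,d\mathsf b_\nu,
\end{equation}
where the $\mathsf b_\nu$ are the independent real Brownian motions which make up $H_t$. Put $|\Gamma|=(\sum_\nu|\Gamma_\nu|^2)^{1/2}$, and let $\alpha>0$ be deterministic.

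\begin{lemma}\label{lem:duhamel}
Fix $B$, a time $s$ and a stopping time $\tau\ge s$. Suppose that $\|\Delta_s\|_s\prec\alpha$, and that $\|\Xi\|_t\prec\alpha\ell_t^2$ and $\||\Gamma|\|_t\prec\alpha\ell_t$ on $[s,\tau]$. Then $\|\Delta_t\|_t\prec\alpha(\ell_t/\ell_s)^2$ on $[s,\tau]$. If the loop is not alternating, or if $\Delta$ is always balanced, then $\|\Delta_t\|_t\prec\alpha$.
\end{lemma}

\begin{proof}
Take $t'$ in a grid of mesh $\eta$. For $t\le t'$,
\[
U_{t,t'}\Delta_t=U_{s,t'}\Delta_s+\int_s^tU_{r,t'}\Xi\,dr+\sum_\nu\int_s^tU_{r,t'}\Gamma_\nu\,d\mathsf b_\nu.
\]
If $\Delta$ is balanced then so are $\Xi$ and the $\Gamma_\nu$. Lemma \ref{lem:prop} bounds the first two terms. Applied to $\sum_\nu\lambda_\nu\Gamma_\nu$ for unit vectors $\lambda$, it bounds the quadratic variation of the third. The exponential martingale inequality then bounds the third term, simultaneously for all sites, all $t\le t'\wedge\tau$ and all $t'$. Finally, if $t'-t\le\eta$ then $U_{t,t'}^{-1}$ has norm $\prec1$, by (\ref{eq:kernel}).
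\end{proof}

\begin{lemma}\label{lem:ward}
Suppose that $\Delta_0=0$, and that $\Xi\prec\alpha\ell_t^2$ and $|\Gamma|\prec\alpha\ell_t$ on $[0,t_1]$. If the loop is alternating, suppose also that the sums of $\Delta$ over $x_1$ and over $x_2$ are $\prec\alpha\ell_t^2$, and that $\Delta$ is symmetric when $k=2$. Then $\Delta\prec\alpha$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
Only the alternating case is new. Let $e$ be the probability on $\bT$ proportional to $\exp(-|x|/\ell_t)$. For $k\ge4$ put
\[
R_iA=e(x_i-x_3)\sum_{x_i}A,\qquad1-R=(1-R_1)(1-R_2).
\]
For $k=2$ and $A$ symmetric with row sums $r$, put
\[
RA(x,y)=(r(x)+r(y))\,e(x-y)-\sum_ae(x-a)r(a)e(a-y).
\]
In both cases $1-R$ is a projection onto the balanced functions, and it preserves bounds of the form $A\prec\alpha$. The functions $R\Delta$ and $\dot R\Delta$ depend only on the two sums of $\Delta$. Hence $R\Delta\prec\alpha$ and $\dot R\Delta\prec\alpha\ell_t^2$, and so $\cL R\Delta\prec\alpha\ell_t^2$. Since $\cL$ preserves balanced functions, $\Delta^\circ=(1-R)\Delta$ satisfies
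\[
d\Delta^\circ=\big(\cL\Delta^\circ+(1-R)(\Xi+\cL R\Delta)-\dot R\Delta\big)dt+\sum_\nu(1-R)\Gamma_\nu\,d\mathsf b_\nu.
\]
Now apply Lemma \ref{lem:duhamel} to $\Delta^\circ$.
\end{proof}

\section{Estimates for the loops}\label{sec:est}

Our first goal is the bound, in operator norm,
\begin{equation}\label{eq:blocks}
\|G_{xy}\|\prec w_t(|x-y|)\quad\text{for every }B.
\end{equation}
Let us note its consequences. It gives $T\prec1$ and $\cC(T)\prec\ell_t^2$ for every loop. By (\ref{eq:qv}) it also gives $|\Gamma|\prec\ell_t/N$ for the martingale $M$.

It also makes distant loops almost independent. Consider a smooth function $\xi$ of $H_t$ which is bounded, together with its gradient, by a power of $N$. Call $\xi$ \textit{local at $x$} if, for all $\epsilon$ and $D$, its derivatives in the entries at distance at least $N^\epsilon\ell_t$ from $x$ are $\prec N^{-D}$. Under (\ref{eq:blocks}), loops and the drift terms in their equations are local at each of their sites.

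\begin{lemma}\label{lem:indep}
Let $\xi_0,\dots,\xi_p$ be local at $x_0,\dots,x_p$, with $|x_j-x_0|\ge N^\epsilon\ell_t$ for $j\ge1$. Then $\Cov(\xi_0,\xi_1\cdots\xi_p)=O(N^{-D})$ for every $D$.
\end{lemma}

\begin{proof}
For independent standard Gaussian vectors $\mathsf b$ and $\mathsf b'$ we have
\[
\Cov(f(\mathsf b),g(\mathsf b))=\int_0^1\E\big(\nabla f(\mathsf b)\cdot\nabla g(\theta\mathsf b+\sqrt{1-\theta^2}\,\mathsf b')\big)\,d\theta.
\]
Both arguments are standard Gaussian, and in each coordinate one of the two derivatives is negligible.
\end{proof}

\begin{proposition}\label{prop:law}
On $[0,1]$ we have (\ref{eq:blocks}), and $X\prec1$ for every loop.
\end{proposition}

\begin{proof}
The claim holds at $t=0$. Assume it on $[0,s]$, and let $t_1\ge s$ satisfy $\ell_{t_1}\le N^{1/20}\ell_s$. We shall prove it on $[0,t_1]$. A bounded number of such steps reaches $t=1$. Write $\Delta^{(k)}=T-K$ for a loop of length $k$.

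\textit{Step 1: the blocks.} Fix a small $\delta>0$ and $B\ge1/\delta$. In this step the constant $C$ in $N^{C\delta}$ is absolute. Let $\tau\le t_1$ be the first time after $s$ at which one of
\begin{equation}\label{eq:boot}
\|G_{xy}\|<N^\delta,\qquad|\Delta^{(1)}|<N^{-3/4},\qquad\|\Delta^{(2)}\|_t<N^{-1/4}
\end{equation}
fails, for some parameters and sites. As $N^{-1}\|G_{xy}\|_{\mathrm{HS}}^2$ is a loop of length two, on $[s,\tau]$ we have
\begin{equation}\label{eq:hs}
\|G_{xy}\|_{\mathrm{HS}}^2\prec Nw_t(|x-y|),\qquad\sum_a\|G_{xa}\|\prec N^{3\delta}\ell_t^2.
\end{equation}
For the second bound we used (\ref{eq:boot}) when $|x-a|\le N^\delta\ell_t$, and the first bound otherwise.

In the equation (\ref{eq:sde}) for $\Delta^{(1)}$, the drift $\Xi$ consists of $\Delta^{(2)}S\Delta^{(1)}$ and $\sigma\cC(T)/N$. So Lemma \ref{lem:duhamel} applies with $\alpha=N^{-1+C\delta}$, and gives $\Delta^{(1)}\prec N^{-1+C\delta}$.

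In the equation for $\Delta^{(2)}(x,y)$, the term $\Delta^{(2)}S\Delta^{(2)}$ has norm $O(N^{-1/2}\ell_t^2)$. The other terms of $\Xi$, and the matrices in (\ref{eq:qv}), contain products of blocks along the paths
\[
y,a,x,y;\qquad y,a,b,x,y;\qquad y,a,x,b,y;\qquad a,x,y,b,
\]
where $|a-b|\le C$ and $x,y$ may be interchanged. Each path has two steps of length at least $\frac12|x-y|-C$, and a third step which joins $a$ or $b$ to $x$ or $y$. We use the Hilbert--Schmidt norm on the first two steps and the operator norm on the rest, and we sum over the third step by (\ref{eq:hs}). This gives the hypotheses of Lemma \ref{lem:duhamel} with $\alpha=N^{-1/2+C\delta}$. Hence $\|\Delta^{(2)}\|_t\prec N^{-2/5+C\delta}$.

For the blocks themselves we have
\[
dG=-G\,dH_t\,G+\sum_{a,b}S_{ab}\Big(\Delta^{(1)}(b)\,GP_aG+\frac\sigma NGP_aGP_bG\Big)dt.
\]
The drift contributes $\prec N^{-1+C\delta}$ to $\|G_{xy}\|$. Since $Y^t$ has the law of $Y$, it remains to bound the martingale $dZ=P_xG\,dY_t\,GP_y$. By (\ref{eq:wick}), (\ref{eq:hs}) and (\ref{eq:ward}),
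\[
\frac{\|dZ\,dZ^*\|}{dt}=\Big\|\sum_{a,b}S_{ab}\frac{\|G_{by}\|_{\mathrm{HS}}^2}N\,G_{xa}(G_{xa})^*\Big\|\prec\|(GG^*)_{xx}\|\le CN^\delta\ell_t^2,
\]
and likewise for $dZ^*dZ$.

We now use the matrix Freedman inequality (cf.\ \cite{t}): if both rates are at most a deterministic function with integral $V$, then $\Pr(\sup\|Z\|\ge r)\le2Ne^{-r^2/2V}$. In this continuous form it follows by applying It\^o's formula to $\Tr\,e^{\theta\tilde Z}$, where $\tilde Z$ is the Hermitian dilation of $Z$, and using $\partial_\epsilon^2\Tr\,e^{A+\epsilon W}|_{\epsilon=0}\le\Tr(W^2e^A)$. We obtain $\|G_{xy}\|\prec N^{\delta/2}$.

For small $\delta$ all three bounds in (\ref{eq:boot}) have been improved, so they hold on $[s,t_1]$ with overwhelming probability. Since $\delta$ is arbitrarily small and $B$ arbitrarily large, we get $\|G_{xy}\|\prec1$, $\Delta^{(1)}\prec N^{-1}$ and $\Delta^{(2)}\prec N^{-1/4}$. Interpolating the first of these with (\ref{eq:hs}) gives (\ref{eq:blocks}).

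\textit{Step 2: length two.} Suppose that $\Delta^{(2)}\prec\alpha_0$ on $[0,t_1]$. Then $\Xi\prec\alpha\ell_t^2$ and $|\Gamma|\prec\alpha\ell_t$ with $\alpha=\alpha_0^2+N^{-1}$. We claim that $\Delta^{(2)}\prec\alpha$. Using this twice gives $\Delta^{(2)}\prec N^{-1}$.

By (\ref{eq:ward}), Lemma \ref{lem:ward} proves the claim for non-alternating loops and for the symmetric part of alternating ones. If $\sigma\ne0$ then $G^t=G$, so loops of length two are symmetric and we are done.

Let $\sigma=0$, and consider the equation for the antisymmetric part. Its row sums vanish by (\ref{eq:ward}), hence so do those of its $\Xi$ and $\Gamma_\nu$. Also $\E\,\Xi=0$, since this function is both antisymmetric and invariant under translations and $x\mapsto-x$. By the proofs of Lemmas \ref{lem:prop} and \ref{lem:duhamel}, we need only bound the term of $U_{r,t}$ with two long factors, and we may ignore the weight. Cut $\bT$ into squares $Q$ of side comparable to $\ell_r$. Applied to $\Xi$, that term is $\sum_Q\xi_Q$, where
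\[
\xi_Q=(t-r)^2\sum_{a\in Q}\sum_b\Xi(a,b)\,g_1(x_1-a)\big(g_2(x_2-b)-g_2(x_2-a)\big).
\]
We have $\xi_Q\prec\alpha\ell_r^2d_Q$ with
\[
d_Q=\ell_r^{-4}\sum_{a\in Q}\sum_hw_r(|h|)\,|g_2(x_2-a-h)-g_2(x_2-a)|.
\]
By Cauchy--Schwarz and (\ref{eq:kernel}), $\sum_Qd_Q^2\prec\ell_r^{-4}\sum_hw_r(|h|)|h|^2\le C$.

The $\xi_Q$ are centred and local. So by Lemma \ref{lem:indep}, a term of $\E|\sum_Q\xi_Q|^{2p}$ is negligible unless each of its squares is within $N^\epsilon\ell_r$ of another. Summing over clusters of at least two squares shows that every $L^{2p}$ norm of $\sum_Q\xi_Q$ is $\prec\alpha\ell_r^2$. Hence its integral over $r$ is $\prec\alpha$.

For the martingale, let $\xi_{Q,\nu}$ be the same expression with $\Gamma_\nu$ in place of $\Xi$. By (\ref{eq:blocks}) it is negligible unless the entry $\nu$ is within $N^\epsilon\ell_r$ of $Q$. So up to a negligible error
\[
\sum_\nu\Big|\sum_Q\xi_{Q,\nu}\Big|^2\prec\sum_Q\sum_\nu|\xi_{Q,\nu}|^2\prec\alpha^2\ell_r^2.
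\]
This proves the claim.

\textit{Step 3: longer loops.} We use induction on the length $k\ge3$. Write each term of $\cQ(T,T)-\cQ(K,K)$ as $T\Delta'+\Delta K'$, where the primed loop is not the longer of the two. The products $\Delta K'$ vanish when $K'$ has length one, and they make up $\cL\Delta^{(k)}$ when $K'$ has length two. Every other product has one factor $\prec1$, and one factor which is $\prec N^{-1}$ by induction. So $\Xi\prec\ell_t^2/N$. By (\ref{eq:ward}), Lemma \ref{lem:formal} and induction, the sums of an alternating $\Delta^{(k)}$ over one site are $\prec\ell_t^2/N$. Lemma \ref{lem:ward} gives $\Delta^{(k)}\prec N^{-1}$.
\end{proof}

\begin{proposition}\label{prop:cov}
Uniformly in $y$,
\[
\Cov(X_{z_1}(0),X_{z_2}(y))-c_0(y)-N^{-1}c_1(y)\prec N^{-2}.
\]
\end{proposition}

\begin{proof}
We measure a moment using the product of the weights of its factors. Loops are deterministically bounded by a power of $N$. So Proposition \ref{prop:law} gives $K\prec1$, and $\mu\prec1$ for every moment. The operators $\cA$ and $\cB$ each cost a factor $\ell_t^2$.

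We first claim that $\mu-\mu^{(0)}\prec N^{-1}$ if $\mu$ has at most one factor, or if all its factors are pure. Both families are preserved by $\cA$, so we may use induction on the total length. The difference solves (\ref{eq:sde}) with $\Gamma=0$ and
\[
\Xi=\cA(\mu-\mu^{(0)})+N^{-1}\cB\mu\prec\ell_t^2/N.
\]
For one factor we apply Lemma \ref{lem:ward}, whose remaining hypotheses follow from Lemma \ref{lem:formal} and induction. Pure loops are not alternating, so in the other case we apply Lemma \ref{lem:prop} to each factor and integrate. This proves the claim.

Now let $\mu$ have one or two factors, each of length one. Then $\cA\mu$ involves only such moments with fewer factors, and $\cB\mu$ involves only moments covered by the claim. So $\Delta=\mu-\mu^{(0)}-N^{-1}\mu^{(1)}$ solves (\ref{eq:sde}) with
\[
\Xi=\cA\Delta+N^{-1}\cB(\mu-\mu^{(0)}).
\]
By Lemma \ref{lem:prop} we get $\Delta\prec N^{-2}$, first for one factor and then for two. The proposition follows.
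\end{proof}

\section{The level correlations}\label{sec:main}

From now on $F_0$ and $F_1$ are those of $\bZ^2$.

\begin{theorem}\label{thm:resolvent}
Fix $\kappa,\epsilon>0$. Suppose that $|\re z_i|\le2-\kappa$, $\eta\le|\im z_i|\le1$ and $N^\epsilon\eta^{-1/2}\le L\le N^{1/\epsilon}$. Then
\begin{multline*}
L^{-2}\,\Cov\big(\Tr(H-z_1)^{-1},\Tr(H-z_2)^{-1}\big)\\
=\partial_1\partial_2\Big(\frac{1+\sigma^2}2F_0+\frac\sigma NF_1\Big)+O\Big(\frac{N^{-2+\epsilon}}\eta\Big).
\end{multline*}
\end{theorem}

\begin{proof}
The left hand side is $\sum_y\Cov(X_{z_1}(0),X_{z_2}(y))$ at $t=1$. For $|y|\le N^{\epsilon/4}\eta^{-1/2}$ we use Proposition \ref{prop:cov}, and the total error is as stated. For larger $y$ the covariance is $O(N^{-D})$ by Lemma \ref{lem:indep}.

For these $y$ the coefficients $c_0(y)$ and $c_1(y)$ are negligible too. They do not depend on the block size, so we may keep $L$ and the $z_i$ and replace $N$ by $N'=N^D$ and by $N'=2N^D$, with $D$ a large integer. Proposition \ref{prop:cov} and Lemma \ref{lem:indep} give $c_0(y)+c_1(y)/N'\prec N'^{-2}$ for both values. Hence both coefficients are $\prec N^{-D}$.

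Lemma \ref{lem:formal} now gives the formula with the kernels of $\bT$. By (\ref{eq:kernel}) and Cauchy's estimates, passing to $\bZ^2$ costs $O(N^Ce^{-cN^\epsilon})$.
\end{proof}

\begin{theorem}\label{thm:main}
Fix $\epsilon>0$, $|E|<2$ and real $f_1,f_2\in C_c^\infty(\mathbb R)$. Suppose that $L\le N^{1/\epsilon}$ and $N^\epsilon L^{-2}\le\omega\le N^{-\epsilon}$, and let $\cN_i=\Tr f_i((H-E)/\omega)$.
\begin{enumerate}
\item (The Altshuler--Shklovskii formula.) We have
\[
\frac{\Cov(\cN_1,\cN_2)}{L^2}=\frac{(1+\sigma^2)\,\omega}{4\pi^2v\sqrt{4-E^2}}\int f_1f_2+O\big(\omega(\omega+N^{-1})\log N\big).
\]
\item (The Kravtsov--Lerner law.) If $f_1$ and $f_2$ have disjoint supports then (\ref{eq:kl}) holds.
\end{enumerate}
\end{theorem}

\begin{proof}
We may take $\epsilon<1$. Let $\tilde f_i$ be an almost analytic extension of $f_i((\cdot-E)/\omega)$, supported within $C\omega$ of $E$, with $|\bar\partial\tilde f_i|\le C\omega^{-1}(|\im z|/\omega)^D$. Put
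\[
I(\Phi)=\frac1{\pi^2}\iint\bar\partial\tilde f_1(z_1)\,\bar\partial\tilde f_2(z_2)\,\Phi(z_1,z_2)\,d^2z_1\,d^2z_2.
\]
By the Helffer--Sj\"ostrand formula, $L^{-2}\Cov(\cN_1,\cN_2)$ is $I$ of the left hand side in Theorem \ref{thm:resolvent}.

Let $\eta=\omega N^{-\epsilon/4}$. That left hand side and the functions $\partial_1\partial_2F_j$ are bounded by $N^C|\im z_1\,\im z_2|^{-C}$. So for large $D$ the region where some $|\im z_i|<\eta$ is negligible. On the rest we use Theorem \ref{thm:resolvent} with $\epsilon/4$. This gives
\[
\frac{\Cov(\cN_1,\cN_2)}{L^2}=\frac{1+\sigma^2}2I(\partial_1\partial_2F_0)+\frac\sigma NI(\partial_1\partial_2F_1)+O(\omega N^{-2+\epsilon}).
\]
For these two functions $\Phi$, Green's theorem shows that $I(\Phi)$ is the integral of $\tilde f_1(E_1)\tilde f_2(E_2)$ against the distribution
\begin{equation}\label{eq:density}
\frac1{2\pi^2}\,\re\big(\Phi(E_1+i0,E_2-i0)-\Phi(E_1+i0,E_2+i0)\big).
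\end{equation}
The second boundary value is bounded, and contributes $O(\omega^2)$.

By Lemma \ref{lem:sing} and (\ref{eq:coords}) we have $I(\partial_1\partial_2F_1)=O(\omega\log N)$. At the cost of $O(\omega^2\log N)$ we may also replace $\partial_1\partial_2F_0$ by $i/(2\pi v\rho(z_1-z_2))$ for $\im z_1>0>\im z_2$. For this function the first term of (\ref{eq:density}) is $\delta(E_1-E_2)/(4\pi^2v\rho)$. This proves the first claim.

If the supports are disjoint, then on them $|u|$ is comparable to $\omega$ and the boundary values are smooth functions. Since $u$ is purely imaginary,
\[
\re\frac1u=0,\qquad\re\frac{\log u}u=\frac\pi{2|u|}.
\]
As $q$, $\phi$ and $\beta(\phi)$ are real, Lemma \ref{lem:sing} shows that (\ref{eq:density}) is $O(\log N)$ for $F_0$. For $F_1$ it is
\[
-\frac{q}{16\pi^3v^2|u|\sin^2\phi}+O(\log^2N)=-\frac1{32\pi^3v^2\rho^3|E_1-E_2|}+O(\log^2N).
\]
Since $32\rho^3=4(4-E^2)^{3/2}$, integrating gives (\ref{eq:kl}).
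\end{proof}

\section{Concluding remarks}

\begin{remark}
Let $\mathsf g=Nv(4-E^2)/2$, and let $r$ be the separation of the two energies in units of the mean level spacing $\pi/(NL^2\rho)$. After division by the square of the mean density, the kernel in (\ref{eq:kl}) becomes
\[
-\frac{\sigma}{8\pi^2\mathsf g^2\,r}.
\]
So the profile, the energy and the band width enter only through $\mathsf g$, which physicists call the dimensionless conductance.
\end{remark}

\begin{remark}
We have treated Gaussian entries with a block profile, in volumes polynomial in $N$. The results of \cite{ek1,ek2} allow more general entries and profiles, and we have not extended (\ref{eq:kl}) to those. For complex matrices our theorem shows that any $1/\omega$ correlation is smaller than in the real case by at least a factor $N^{1-\epsilon}$. Finding its coefficient would require the maps with two faces on the torus.
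\end{remark}

\begin{thebibliography}{XX}

\bibitem{as} B.~L.~Altshuler and B.~I.~Shklovskii, Repulsion of energy levels and conductivity of small metal samples, \textit{Sov. Phys. JETP} \textbf{64} (1986), 127--135.

\bibitem{amsw} C.~Armstrong, J.~A.~Mingo, R.~Speicher, and J.~C.~H.~Wilson, The non-commutative cycle lemma, \textit{J. Combin. Theory Ser. A} \textbf{117} (2010), 1158--1166.

\bibitem{dy} S.~Dubova and K.~Yang, Quantum diffusion and delocalization in one-dimensional band matrices via the flow method, preprint, 2024.

\bibitem{dyyy} S.~Dubova, K.~Yang, H.-T.~Yau, and J.~Yin, Delocalization of two-dimensional random band matrices, arXiv:2503.07606.

\bibitem{ek1} L.~Erd\H{o}s and A.~Knowles, The Altshuler--Shklovskii formulas for random band matrices I: the unimodular case, \textit{Comm. Math. Phys.} \textbf{333} (2015), 1365--1416.

\bibitem{ek2} L.~Erd\H{o}s and A.~Knowles, The Altshuler--Shklovskii formulas for random band matrices II: the general case, \textit{Ann. Henri Poincar\'e} \textbf{16} (2015), 709--799.

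\bibitem{er} L.~Erd\H{o}s and V.~Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.

\bibitem{fs} O.~Feldheim and S.~Sodin, A universality result for the smallest eigenvalues of certain sample covariance matrices, \textit{Geom. Funct. Anal.} \textbf{20} (2010), 88--123.

\bibitem{gj} I.~Goulden and D.~Jackson, Maps in locally orientable surfaces and integrals over real symmetric surfaces, \textit{Can. J. Math.} \textbf{49} (1997), 865--882.

\bibitem{h} S.~Hikami, Anderson localization in a nonlinear-$\sigma$-model representation, \textit{Phys. Rev. B} \textbf{24} (1981), 2671--2679.

\bibitem{kl} V.~E.~Kravtsov and I.~V.~Lerner, Level correlations driven by weak localization in 2D systems, \textit{Phys. Rev. Lett.} \textbf{74} (1995), 2563--2566.

\bibitem{ly} X.~Lai and F.~Yang, Localization lengths for two-dimensional random band matrices: exponential lower bounds, arXiv:2609.24426.

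\bibitem{m} J.~A.~Mingo, Non-crossing annular pairings and the infinitesimal distribution of the GOE, arXiv:1808.02100.

\bibitem{mw} M.~Mulase and A.~Waldron, Duality of orthogonal and symplectic matrix integrals and quaternionic Feynman graphs, \textit{Comm. Math. Phys.} \textbf{240} (2003), 553--586.

\bibitem{sw} P.~von Soosten and S.~Warzel, Random characteristics for Wigner matrices, \textit{Electron. Commun. Probab.} \textbf{24} (2019).

\bibitem{t} J.~A.~Tropp, Freedman's inequality for matrix martingales, \textit{Electron. Commun. Probab.} \textbf{16} (2011), 262--270.

\bibitem{w} F.~Wegner, Disordered system with $n$ orbitals per site: $n=\infty$ limit, \textit{Phys. Rev. B} \textbf{19} (1979), 783--792.

\bibitem{yy} H.-T.~Yau and J.~Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.

\end{thebibliography}
\end{document}
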